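# Sharp and dimension-free eigenvalue ratios under a lower Ricci bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the sharp inequality $\lambda_k\le k^2\lambda_1$, for every $k$, on convex Euclidean domains with Neumann conditions and on compact weighted manifolds of nonnegative Ricci curvature. This settles a conjecture previously known for $k=2,3$ on convex domains. We also prove that $\mathrm{Ric}\ge -K$ implies $\lambda_k\le C_0(k/l)^2(\lambda_l+K)$ for all $k\ge l\ge1$, with an absolute constant $C_0$. In particular, Funano's conjecture $\lambda_{k+1}\le C\lambda_k$ holds.

## 1. Introduction

Let $M$ be a compact connected smooth Riemannian manifold of dimension $n\ge 1$ whose boundary is empty or convex ($\mathrm{II}\ge0$). Let $\mu=e^{-V}\mathrm{vol}$ be a probability measure with $V$ smooth, and assume
$$\mathrm{Ric}+\mathrm{Hess}\,V\ge -K,\qquad K\ge0 .$$
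Put $L=\Delta-\nabla V\cdot\nabla$, with Neumann conditions if $\partial M\neq\emptyset$. Let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $-L$.

### Previous results

Buser [5] bounded $\lambda_1$ in terms of the Cheeger constant, and Ledoux [15] made this bound dimension-free. Benson [4], extending work of Agol, bounded every $\lambda_k$ in terms of the Cheeger constant by a Sturm–Liouville comparison. His bounds grow like $k^2$. The underlying question is how strongly the bottom of the spectrum controls the rest.

For $K=0$, Funano and Shioya [13] proved $\lambda_k\le C_k\lambda_1$, and Funano [8] obtained $C_k=e^{ck}$. Liu [17], using the improved Cheeger inequality of [14], proved $\lambda_k\le 641k^2\lambda_1$. Two conjectures remained.

* **The sharp ratio conjecture** asserts that $\lambda_k\le k^2\lambda_1$ on convex domains ([3, Conjecture 3.2]; see [18] for its history). The case $k=2$ is attributed to Henrot, and its planar form goes back to Ashbaugh and Benguria [2]. Tang and Zhang [18] recently proved the cases $k=2,3$ and left $k\ge4$ open.
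* **Funano's conjecture** [8, 10, 11] asserts that $\lambda_{k+1}\le C\lambda_k$ on convex domains, with $C$ independent of $k$ and $n$. Funano proved this with $C$ replaced by $C(n\log k)^2$ [9] and by $Cn^4$ [11]. More recently he proved $\lambda_k\le Cn^{10}(k/l)^2\lambda_l$ for $k\ge l$ [12].

### New results

We prove both conjectures, in greater generality.

**Theorem 1.** *If $K=0$, then $\lambda_k\le k^2\lambda_1$ for every $k\ge1$.*

**Theorem 2.** *There is an absolute constant $C_0$ such that, for all $K\ge0$ and $k\ge l\ge1$,*
$$\lambda_k\le C_0\Big(\frac kl\Big)^2(\lambda_l+K).$$
*In particular, $\lambda_{k+1}\le\lambda_{2k}\le4C_0\lambda_k$ when $K=0$.*

Both theorems hold, with $K=0$, on every bounded convex domain in $\mathbb R^n$. Indeed, such a domain is a Hausdorff limit of smooth convex domains, and the Neumann eigenvalues converge (see [18, §4]).

The box $[0,1]\times[0,1/k]^{n-1}$ has $\lambda_j=\pi^2j^2$ for $j\le k$. So Theorem 1 is sharp for every $k$ and $n$, and the factor $(k/l)^2$ in Theorem 2 is optimal. We do not optimize $C_0$.

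Theorem 2 also gives a higher-order form of the Buser–Benson bounds. Let $h_l$ be the infimum of $\max_i \mathrm{Per}_\mu(U_i)/\mu(U_i)$ over disjoint nonempty smooth open sets $U_0,\dots,U_l$. Thus $h_1$ is the Cheeger constant.

**Corollary 3.** *If $M$ is closed, then $\lambda_k\le 16C_0(k/l)^2(h_l^2+K)$ for all $k\ge l\ge1$.*

For $l=1$, Theorem 2 and Corollary 3 follow, up to the value of the constant, from [15, 17]. What is new is the optimal dependence on both indices.

### Methods

For Theorem 1 we take a first eigenfunction $u$, write $\sqrt{\lambda_1}\,u+i|\nabla u|=\rho e^{i\theta}$, and use the test functions $\rho^{k^2/2}\varphi(\theta)$. Bochner's formula becomes a first-order system for the coefficients of the resulting Sturm–Liouville problem. We then find an explicit subsolution of its Prüfer equation. Prüfer angles were used for sharp ratios of one-dimensional Schrödinger eigenvalues in [1].

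For Theorem 2 we map $M$ to $\mathbb R^l$ by its first $l$ eigenfunctions, as is done for higher-order Cheeger inequalities [16]. We show that the energy measure of this map is at least one-dimensional in a quantitative sense, and convert that into a count of eigenvalues.

The two proofs are independent, and notation is local to each section. In both, curvature enters only through Bochner's formula: if $Lf=-\lambda f$ with Neumann conditions, and $\mathbf n$ is the outer normal, then
$$\tfrac12L|\nabla f|^2\ge|\mathrm{Hess}\,f|^2-(\lambda+K)|\nabla f|^2,\qquad \partial_{\mathbf n}|\nabla f|^2=-2\,\mathrm{II}(\nabla f,\nabla f)\le0. \tag{1}$$

## 2. Proof of Theorem 1

Fix $k\ge2$ and scale the metric so that $\lambda_1=1$. For $\theta\in(0,\pi)$ write
$$c=\cot\theta,\qquad p=1+c^2,\qquad m=k^2-p .$$
Then $c'=-p$ and $p'=-2cp$.

### 2.1. A first-order system

Let $u$ be an eigenfunction with $Lu=-u$, and put $v=|\nabla u|$. By (1), the function $v_\varepsilon=(v^2+\varepsilon^2)^{1/2}$ satisfies $Lv_\varepsilon\ge-v_\varepsilon$ and $\partial_{\mathbf n}v_\varepsilon\le0$. Letting $\varepsilon\to0$ gives
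$$\int(\chi v-\nabla\chi\cdot\nabla v)\,d\mu\ge0$$
for every Lipschitz $\chi\ge0$. This positive functional is integration against a finite measure $\sigma\ge0$ on $M$. Hence the Lipschitz function $w=u+iv$ satisfies
$$\int(\chi w-\nabla\chi\cdot\nabla w)\,d\mu=i\int\chi\,d\sigma \tag{2}$$
for all complex Lipschitz $\chi$, the dot product being complex bilinear.

Put $\rho=|w|$. On $\{\rho>0\}$ write $w=\rho e^{i\theta}$ with $\theta\in[0,\pi]$, and let $\ell=\log\rho$. Push forward by $\theta$, from $\{\rho>0\}$, to define measures on $[0,\pi]$:
$$A=\theta_*(\rho^{k^2}|\nabla\theta|^2\mu),\qquad B=\theta_*(\rho^{k^2}\mu),\qquad C=\theta_*(\rho^{k^2}|\nabla\ell|^2\mu),$$
$$D=\theta_*(\rho^{k^2}\,\nabla\theta\cdot\nabla\ell\;\mu),\qquad Q=\theta_*(\rho^{k^2-1}\sigma).$$
They are finite because $\rho^2(|\nabla\theta|^2+|\nabla\ell|^2)=|\nabla w|^2$ is bounded.

We have $\nabla u=\rho(\cos\theta\,\nabla\ell-\sin\theta\,\nabla\theta)$ and $|\nabla u|=\rho\sin\theta$. So $|\nabla\theta-c\nabla\ell|=1$ where $0<\theta<\pi$, and therefore
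$$B=A-2cD+c^2C\quad\text{on }(0,\pi). \tag{3}$$

In (2) take $\chi=\rho^{k^2}\varphi(\theta)/w$, extended by zero, with $\varphi\in C_c^\infty(0,\pi)$ real. Then
$$\nabla\chi\cdot\nabla w=\rho^{k^2}\big((k^2-1)\varphi\nabla\ell+(\varphi'-i\varphi)\nabla\theta\big)\cdot(\nabla\ell+i\nabla\theta).$$
The imaginary and real parts of (2), together with (3), give the following identities of distributions on $(0,\pi)$:
$$\begin{aligned}A'&=(k^2-2)D+Q\cos\theta,\\ D'&=(k^2-1)C+A-B+Q\sin\theta=mC+2cD+Q\sin\theta.\end{aligned} \tag{4}$$
Thus $A$ and $D$ have densities of locally bounded variation on $(0,\pi)$, which we denote by the same letters. Put $Z=A-cD$. From (3) and (4),
$$Z'=m(D-cC),\qquad c(D-cC)=Z-B. \tag{5}$$

The matrix of measures $\begin{pmatrix}A&D\\D&C\end{pmatrix}$ is positive semidefinite. Denoting densities of absolutely continuous parts by a subscript, we obtain
$$D^2\le AC_{\rm ac},\qquad Z^2\le AB_{\rm ac}\qquad\text{a.e.} \tag{6}$$

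**Lemma 4.** *The functions $A$ and $Z$ have positive lower bounds on compact subintervals of $(0,\pi)$. If $a\in(0,\pi/2)$ is not an atom of $C$, then*
$$Z(a)\tan a\le\int_{[0,a)}\Big(\frac{\cos\theta}{\cos a}\Big)^{k^2}dB. \tag{7}$$
*The mirror-image inequality holds at $\pi-a$.*

*Proof.* Replacing $u$ by $-u$ replaces $\theta$ by $\pi-\theta$. So it suffices to work near $\pi/2$ and on $(0,\pi/2)$.

The function $u$ changes sign. Hopf's lemma, applied to a small interior ball in $\{u>0\}$ touching the nodal set, gives an interior point with $u=0$ and $\nabla u\ne0$. Near this point $\theta$ is smooth, and at it $\theta=\pi/2$ and $|\nabla\theta|=1$. By the coarea formula, $A$ and $B_{\rm ac}$ have positive lower bounds near $\pi/2$. So does $Z$, because $D$ is locally bounded and $c(\pi/2)=0$.

At a maximum point of $u$ we have $u>0$ and $\nabla u=0$, so $\theta=0$. Since $Lu\neq0$ there, $\nabla u$ does not vanish identically nearby. Hence $B((0,\varepsilon))>0$ for every $\varepsilon>0$.

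On $(0,\pi/2)$ put $J=Z\sin\theta\cos^{k^2-1}\theta$. By (5),
$$J'=-m\sin^2\theta\,\cos^{k^2-2}\theta\;B.$$
So $J$ is nondecreasing up to $\arcsin(1/k)$ and nonincreasing afterwards. We have $J(\pi/2-)=0$ because $Z$ is locally bounded. By (6), $Z$ is integrable, so $J/\theta$ is integrable near $0$, and monotonicity forces $J(0+)=0$.

Since $B$ has mass arbitrarily close to both ends of $(0,\pi/2)$, it follows that $J$, and hence $Z$, has a positive lower bound on each compact subinterval. Integrating $J'$ from $0$ to $a$ and using $-m\le c^2$ gives (7).

Finally, (6) now shows that $1/A$ is locally integrable on $(0,\pi/2)$. By (4), locally $A'\ge-N$ for some constant $N>0$. For small fixed $\varepsilon$ this gives
$$\int_{\theta-\varepsilon}^{\theta}\frac{dx}{A(x)}\ge\frac1N\log\Big(1+\frac{N\varepsilon}{A(\theta)}\Big).$$
So $A$ is locally bounded away from zero. ∎

Define
$$E=C-\frac{D^2}{A}\,d\theta\ \ge0,\qquad y=\frac DA,\qquad z=\frac ZA=1-cy>0.$$
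Equations (3) and (4) become
$$A'=(k^2-2)D+Q\cos\theta,\quad D'=\frac{mD^2}{A}+2cD+mE+Q\sin\theta,\quad B=\frac{Z^2}A+c^2E. \tag{8}$$

### 2.2. The Sturm–Liouville estimate

Choose $a\in(0,\pi/2)$ with $k\sin a<1$, such that neither $a$ nor $\pi-a$ is an atom of $C$ or $Q$. Put $I=[a,\pi-a]$ and $b=\arcsin(k\sin a)$. Then $0<ka<b<\pi/2$. On $H^1(I)$ define
$$q(\varphi)=\int_IA\Big(\varphi'+\frac{k^2}2y\varphi\Big)^2d\theta+\int_I\varphi^2\,d\Big(\frac{k^4}4E-k^2B\Big)-k\tan b\sum_{\theta\in\partial I}Z(\theta)\varphi(\theta)^2 .$$

**Proposition 5.** *The form $q$ is nonpositive on a subspace of dimension $k+1$.*

*Proof.* In Steps 1–3 we assume that all coefficients are smooth on $I$. These steps use only (8) and the conditions $A,Z>0$ and $E,Q\ge0$.

**Step 1: the Prüfer equation.** With $P=A(\varphi'+\frac{k^2}2y\varphi)$, the Euler–Lagrange equation of $q$ is
$$P'=\frac{k^2}2yP+\Big(\frac{k^4}4E-k^2B\Big)\varphi. \tag{9}$$
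For a nonzero solution write $\varphi=R\cos\psi$ and $P=-kZR\sin\psi$, with $R>0$. From (8) and (9),
$$\frac{Z'}Z=my-\frac{cmE}Z,\qquad \Big(\frac P\varphi\Big)'=k^2y\frac P\varphi-\frac1A\Big(\frac P\varphi\Big)^2-\frac{k^2Z^2}A+\Big(\frac{k^4}4-k^2c^2\Big)E.$$
Hence $\psi'=\mathcal F(\theta,\psi)$, where
$$\mathcal F(\theta,\psi)=kz+py\sin\psi\cos\psi+\frac EZ\Big[k\Big(c^2-\frac{k^2}4\Big)\cos^2\psi+cm\sin\psi\cos\psi\Big]. \tag{10}$$

**Step 2: a subsolution.** Put
$$X(\theta,\psi)=k-\frac pk\sin^2\psi=k\cos^2\psi+\frac mk\sin^2\psi .$$
Define a smooth function $\Psi(\theta,t)$ on $(0,\pi)\times\mathbb R$ by
$$\Psi_t=X(\theta,\Psi),\qquad\Psi(\theta,0)=k\theta .$$
Since $|\sin k\theta|<k\sin\theta$, we have $X(\theta,k\theta)>0$. An orbit cannot reach a zero of $X(\theta,\cdot)$, so $X(\theta,\Psi(\theta,t))>0$ for all $t$.

Let
$$\tau(\theta)=\frac{\log z}{2c}=\frac{\log(1-cy)}{2c},\qquad\bar\psi(\theta)=\Psi(\theta,\tau(\theta)).$$
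Both functions extend smoothly across $c=0$. We claim that
$$\bar\psi'\le\mathcal F(\theta,\bar\psi)\quad\text{on }I. \tag{11}$$

By continuity we may assume $c\ne0$. From (8),
$$(\log z)'=(1-c^2)y-\frac{cmE}Z-\frac{Q\cos\theta}A .$$
Using $y=(1-z)/c$, we obtain
$$\tau'=z-1-\frac{p\,(z-1-2c\tau)}{2c^2}-\frac{mE}{2Z}-\frac{Q\sin\theta}{2A}.$$
Substitute this in $\bar\psi'=\Psi_\theta+X\tau'$, subtract from (10), and complete the square in the coefficient of $E$. The result is
$$\begin{aligned}\mathcal F(\theta,\bar\psi)-\bar\psi'={}&X\,Y(\tau)+\frac{XQ\sin\theta}{2A}\\&+\frac EZ\Big[\frac{(m\sin\bar\psi+kc\cos\bar\psi)^2}{2k}+\frac{k(k^2-2)}4\cos^2\bar\psi\Big].\end{aligned} \tag{12}$$
Here, for fixed $\theta$, the function $Y$ is given by
$$Y(t)=\frac{k\zeta-\frac pc(\zeta-1)\sin\Psi\cos\Psi-\Psi_\theta}{X}-(\zeta-1)+\frac{p\,(\zeta-1-2ct)}{2c^2},$$
where $\zeta=e^{2ct}$, $\Psi=\Psi(\theta,t)$ and $X=X(\theta,\Psi)$. The last two terms of (12) are nonnegative. It remains to show that $Y\ge0$.

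Put
$$W=\frac{\sin^2\Psi}{kX}\ge0,\qquad S=\frac{\sin\Psi\cos\Psi}X .$$
Then $k/X=1+pW$, so
$$Y=1+p\Big[\zeta W-\frac{\zeta-1}cS+\frac{\zeta-1-2ct}{2c^2}\Big]-\frac{\Psi_\theta}X .$$
At $t=0$ we have $\zeta=1$ and $\Psi_\theta=k$, so $Y(0)=0$. The equation $\Psi_t=X$ gives
$$W_t=2S,\qquad S_t=1-2mW,\qquad\Big(\frac{\Psi_\theta}X\Big)_t=\frac{(\partial_\theta X)(\theta,\Psi)}X=2cpW .$$
Consequently
$$\frac{Y_t}p=2c\zeta W-\frac{\zeta-1}c(1-2mW)+\frac{\zeta-1}c-2cW=2(k^2-1)\,W\,\frac{e^{2ct}-1}c .$$
This is nonnegative for $t\ge0$ and nonpositive for $t\le0$. Hence $Y\ge0$, which proves (11).

**Step 3: counting zeros.** For $\theta\in\partial I$, the function $X(\theta,\cdot)$ vanishes at $\pm b$ modulo $\pi$. Since $0<ka<b$, it follows that
$$\bar\psi(a)<b,\qquad\bar\psi(\pi-a)>k\pi-b .$$
Take a solution of (9) with $\psi(a)=b$. By (11) and ODE comparison, $\psi(\pi-a)>k\pi-b$.

Let $x_0=a$. For $1\le j\le k$, let $x_j$ be the first point where $\psi=(j-\frac12)\pi$. Let $x_{k+1}$ be the first point where $\psi=(k+\frac12)\pi$ if there is one, and $\pi-a$ otherwise. The $k+1$ functions $\varphi\mathbf 1_{[x_j,x_{j+1}]}$ belong to $H^1(I)$, are nonzero, and are $q$-orthogonal.

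By (9), the integrand of $q$ equals $(P\varphi)'$. So $q$ vanishes on each of these functions, except possibly the last one when $\psi$ does not reach $(k+\frac12)\pi$. In that case its value is
$$-kZ\varphi^2(\tan\psi+\tan b)\big|_{\pi-a}\le0 .$$
This proves the proposition for smooth coefficients.

**Step 4: approximation.** In general, mollify $A,D,E,Q$ on a neighbourhood of $I$, at scales tending to zero. Call the mollified sources $E_j,Q_j\ge0$.

The mollifications of $(A,D)$ are uniformly bounded, and they converge almost everywhere and on $\partial I$. By Lemma 4, the corresponding functions $A$ and $A-cD$ have uniform positive lower bounds. The mollifications satisfy the two differential equations in (8), with sources $E_j,Q_j$, up to errors tending to zero in $L^1(I)$.

By Gronwall's inequality, the exact solutions $(A_j,D_j)$ with the same values at $a$ exist on $I$ for large $j$ and differ from the mollifications by $o(1)$ uniformly. Define $Z_j,y_j,B_j,q_j$ by the formulas above. Steps 1–3 give $(k+1)$-dimensional spaces on which $q_j\le0$.

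The functions $A_j$, $1/A_j$, $D_j$ and the masses of $E_j$ are uniformly bounded. Using $\|\varphi\|_\infty^2\le\varepsilon\|\varphi'\|_2^2+C_\varepsilon\|\varphi\|_2^2$, we get
$$q_j(\varphi)\ge c_1\|\varphi\|_{H^1}^2-c_2\|\varphi\|_{2}^2$$
with $c_1,c_2>0$ independent of $j$. So $L^2$-orthonormal bases of these spaces converge along a subsequence, weakly in $H^1$ and uniformly, to an orthonormal family.

For any fixed linear combination $\varphi_j\to\varphi$ of the basis elements, $\sqrt{A_j}(\varphi_j'+\frac{k^2}2y_j\varphi_j)$ converges weakly in $L^2$ to $\sqrt A(\varphi'+\frac{k^2}2y\varphi)$. The other terms of $q_j(\varphi_j)$ converge, since $E$ has no atoms on $\partial I$. Thus $q(\varphi)\le\liminf q_j(\varphi_j)\le0$. ∎

### 2.3. Conclusion

Extend $\varphi\in H^1(I)$ continuously to $[0,\pi]$ by multiples of $|\cos\theta|^{k^2/2}$ on the two end intervals. Put $\Phi=\rho^{k^2/2}\varphi(\theta)$, with $\Phi=0$ where $\rho=0$.

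Suppose first that $\varphi$ is Lipschitz. Then $\Phi$ is Lipschitz, and the definitions of $A,B,C,D$ give
$$\int_{\{\theta\in I\}}(|\nabla\Phi|^2-k^2\Phi^2)\,d\mu=q(\varphi)+k\tan b\sum_{\partial I}Z\varphi^2 .$$
By (7) and its mirror image, the last term is at most
$$\frac{k\tan b}{\tan a}\int_{\{\theta\notin I\}}\Phi^2d\mu,\qquad\text{and}\qquad \frac{k\tan b}{\tan a}=k^2\frac{\cos a}{\cos b}\ge k^2 .$$
On each of $\{\theta<a\}$ and $\{\theta>\pi-a\}$, the function $\Phi$ is a multiple of $|u|^{k^2/2}$. So $|\nabla\Phi|\le\frac{k^2}2|\Phi|\tan a$ there. Altogether,
$$\int|\nabla\Phi|^2d\mu\le q(\varphi)+\Lambda_a\int\Phi^2d\mu,\qquad\Lambda_a=k^2\frac{\cos a}{\cos b}+\frac{k^4}4\tan^2a. \tag{13}$$

By density, $\varphi\mapsto\Phi$ is a bounded linear map $H^1(I)\to H^1(M)$, and (13) holds for all $\varphi\in H^1(I)$. The map is injective because $B\ge(Z^2/A)\,d\theta$ on $I$.

Proposition 5 and the min–max principle give $\lambda_k\le\Lambda_a$. Letting $a\to0$ through admissible values gives $\lambda_k\le k^2$. This proves Theorem 1. ∎

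## 3. Proof of Theorem 2

Scale the metric so that $\lambda_l+K=1$. Derivatives of vector-valued functions are measured in the Hilbert–Schmidt norm.

Let $f_1,\dots,f_l$ be orthonormal eigenfunctions for $\lambda_1,\dots,\lambda_l$. Define
$$F=\big(f_i/\sqrt{\lambda_i}\big)_{i=1}^l:M\to\mathbb R^l,\qquad \nu=|\nabla F|^2\mu,\qquad r=\big(1+|\nabla F|^2+|LF|^2\big)^{1/2}.$$
The gradients of the coordinates of $F$ are orthonormal in $L^2(\mu)$. Hence $\nu(M)=l$, and for every orthogonal projection $P$ of $\mathbb R^l$,
$$\int|\nabla (PF)|^2d\mu=\operatorname{rank}P. \tag{14}$$

Each of $|LF|^2$, $|\nabla LF|^2$ and $|\mathrm{Hess}\,F|^2$ has integral at most $l$, the last by (1). Since $|\nabla r|^2\le|\mathrm{Hess}\,F|^2+|\nabla LF|^2$, we obtain
$$\int r^2d\mu\le3l,\qquad\int|\nabla r|^2d\mu\le2l. \tag{15}$$

For smooth $\eta:M\to\mathbb R$ put
$$\mathcal Q(\eta)=\int\big[(3r^2+|\nabla r|^2)\eta^2+r^2|\nabla\eta|^2\big]d\mu .$$
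By (15), $\mathcal Q(1)\le11l$.

### 3.1. A small-ball estimate

**Lemma 6.** *Let $P$ be an orthogonal projection of $\mathbb R^l$, let $z\in\mathbb R^l$, and put $G=P(F-z)$. For every smooth $\eta$ and every $\varepsilon>0$,*
$$\int_{\{|G|\le\varepsilon r\}}\eta^2|\nabla G|^2d\mu\le\varepsilon\,\mathcal Q(\eta).$$

*Proof.* Note that $|\nabla G|\le r$ and $|LG|\le r$. The map $T=\varepsilon r\,G/\max(\varepsilon r,|G|)$ is Lipschitz, and $|T|\le\varepsilon r$. On $\{|G|\le\varepsilon r\}$ we have $\nabla T=\nabla G$ almost everywhere. On the complement,
$$\langle\nabla T,\nabla G\rangle=\frac{\varepsilon r}{|G|}\big(|\nabla G|^2-|\nabla|G||^2\big)+\varepsilon\nabla r\cdot\nabla|G|\ge-\varepsilon r|\nabla r| .$$
So the integral to be estimated is at most
$$\int\eta^2\big(\langle\nabla T,\nabla G\rangle+\varepsilon r|\nabla r|\big)d\mu .$$
Integrating by parts, with $\partial_{\mathbf n}G=0$, bounds this by
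$$\varepsilon\int\big(r^2\eta^2+2r^2|\eta||\nabla\eta|+r|\nabla r|\eta^2\big)d\mu\le\varepsilon\,\mathcal Q(\eta).\qquad∎$$

### 3.2. A map into Hilbert space

There is a smooth map $e$ from $\mathbb R^l\times(0,\infty)$ to the unit sphere of a separable real Hilbert space $\mathcal H$ such that
$$\langle e(z,s),e(z',s')\rangle=\frac{2ss'}{s^2+s'^2+|z-z'|^2}. \tag{16}$$
This is the classical kernel $1/\cosh(\mathrm{dist})$ on hyperbolic space; compare [7]. Explicitly, take
$$\beta=\frac{(2z,\ |z|^2+s^2-1)}{|z|^2+s^2+1}\in\mathbb R^{l+1},\qquad e(z,s)=\sqrt{1-|\beta|^2}\ \bigoplus_{j\ge0}\beta^{\otimes j}.$$
Summing a geometric series gives (16). In turn, (16) gives $|de|^2=(|dz|^2+ds^2)/s^2$.

Put $\Theta(x)=e(F(x),r(x))$. Then
$$\int r^2|\nabla\Theta|^2d\mu\le3l,\qquad\langle\Theta(x),\Theta(y)\rangle^2\le\Big(1+\frac{|F(x)-F(y)|^2}{r(y)^2}\Big)^{-1}. \tag{17}$$
The first bound follows from (15). The second follows from (16) and the arithmetic–geometric mean inequality.

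We will remove from $\Theta$ the few directions in which $\mathcal Q$ is large. To show that a definite part of $\Theta$ survives, we use an elementary form of column subset selection; compare [6].

**Lemma 7.** *Let $\xi_1,\dots,\xi_N\in\mathcal H$ be unit vectors, and let $d_i$ be the distance from $\xi_i$ to the span of the others. For every orthogonal projection $R$ of finite rank,*
$$\sum_i d_i^2\le2\operatorname{rank}R+2\sum_i|(1-R)\xi_i|^2 .$$

*Proof.* Let $(\pi_{ij})$ be the orthogonal projection of $\mathbb R^N$ onto the subspace $\{(\langle R\xi_j,\xi\rangle)_j:\xi\in\mathcal H\}$. Its trace is at most $\operatorname{rank}R$. Put
$$y_i=\sum_j(\delta_{ij}-\pi_{ij})\xi_j=\sum_j(\delta_{ij}-\pi_{ij})(1-R)\xi_j .$$
The second expression gives $\sum|y_i|^2\le\sum|(1-R)\xi_i|^2$. The first gives $(1-\pi_{ii})d_i\le|y_i|$. As $d_i\le1$ and $0\le\pi_{ii}\le1$, we get $d_i^2\le(|y_i|+\pi_{ii})^2\le2|y_i|^2+2\pi_{ii}$. Now sum over $i$. ∎

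**Lemma 8.** *Let $\kappa=10^6$ and $\delta=10^{-5}$. There is an orthogonal projection $R$ of $\mathcal H$ such that $\Psi=(1-R)\Theta$ satisfies*
$$\mathcal Q(\langle\Psi,\xi\rangle)\le\kappa|\xi|^2\quad\text{for all }\xi\in\mathcal H,\qquad\int|\Psi|^2d\nu\ge\delta l .$$

*Proof.* The nonnegative quadratic form $\xi\mapsto\mathcal Q(\langle\Theta,\xi\rangle)$ has trace
$$\mathcal Q(1)+\int r^2|\nabla\Theta|^2d\mu\le14l .$$
Let $R$ project onto its eigenspaces with eigenvalues greater than $\kappa$. Then the first assertion holds, and $\operatorname{rank}R\le14l/\kappa$.

Let $N=\lceil l/2\rceil$, and fix any points $x_1,\dots,x_{N-1}\in M$. Let $P$ project onto the orthogonal complement of $F(x_1),\dots,F(x_{N-1})$, so that $\operatorname{rank}P\ge l/2$. Apply Lemma 6 with $z=0$, $\eta=1$ and $\varepsilon=1/44$. Together with (14), it gives
$$\nu\{|PF|>r/44\}\ge\frac l2-\frac{11l}{44}=\frac l4. \tag{18}$$

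Let $d(x)$ be the distance from $\Theta(x)$ to the span of $\Theta(x_1),\dots,\Theta(x_{N-1})$. Put $\Theta^*=e(F-2PF,r)$. The reflection $1-2P$ fixes each $F(x_i)$. By (16), $\Theta(x)-\Theta^*(x)$ is therefore orthogonal to each $\Theta(x_i)$. Since $\Theta$ and $\Theta^*$ are unit vectors,
$$d^2\ge\frac14|\Theta-\Theta^*|^2=\frac{|PF|^2}{r^2+2|PF|^2}.$$
With (18), this yields
$$\frac1l\int d^2\,d\nu\ge\frac1{4(44^2+2)}>\frac1{8000}.$$

Now choose $x_1,\dots,x_N$ independently with law $\nu/l$, and apply Lemma 7 to $\xi_i=\Theta(x_i)$. By the last estimate and symmetry, each $d_i^2$ has expectation greater than $1/8000$. Hence
$$\frac1{8000}\le\frac{2\operatorname{rank}R}N+\frac2l\int|\Psi|^2d\nu\le\frac{56}\kappa+\frac2l\int|\Psi|^2d\nu .$$
The second assertion follows. ∎

### 3.3. Counting eigenvalues

For an integer $j\ge1$ define maps from $M$ to $\mathcal H^{\otimes(j+1)}$ by
$$\Phi=r\,\Psi\otimes\Theta^{\otimes j},\qquad\Xi=\frac{|\nabla F|^2}{r^2}\,\Phi .$$
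Write $\|\cdot\|$ for the norm of $L^2(\mu;\mathcal H^{\otimes(j+1)})$. By (15) and Lemma 8,
$$\|\Phi\|^2\le3l,\qquad\|\Xi\|^2\le l,\qquad\int\langle\Phi,\Xi\rangle d\mu=\int|\Psi|^2d\nu\ge\delta l. \tag{19}$$

Derivatives of $\Theta$ are orthogonal to $\Theta$. Therefore
$$|\nabla\Phi|^2=|\nabla(r\Psi)|^2+jr^2|\Psi|^2|\nabla\Theta|^2\le|\nabla r|^2+(j+1)r^2|\nabla\Theta|^2 ,$$
and so
$$\int|\nabla\Phi|^2d\mu\le8jl. \tag{20}$$

Let $\Gamma$ be the positive operator on $L^2(\mu)$ with kernel $\langle\Xi(x),\Xi(y)\rangle$, and put $g(s)=(1+js^2)^{-1}$. By (17) and the inequality $(1+s^2)^j\ge1+js^2$,
$$\|\Gamma\|_{\rm HS}^2\le\iint\langle\Psi(x),\Psi(y)\rangle^2\,g\Big(\frac{|F(y)-F(x)|}{r(y)}\Big)\,d\nu(y)\,d\nu(x).$$
For fixed $x$, the function $\eta=\langle\Psi(x),\Psi(\cdot)\rangle$ satisfies $\mathcal Q(\eta)\le\kappa$. Write $g(s)=\int_s^\infty(-g')$, and apply Lemma 6 with $P=1$ and $z=F(x)$. The inner integral is then at most
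$$\kappa\int_0^\infty\varepsilon\,(-g'(\varepsilon))\,d\varepsilon=\frac{\pi\kappa}{2\sqrt j}.$$
Thus
$$\|\Gamma\|_{\rm HS}^2\le\frac{2\kappa l}{\sqrt j}. \tag{21}$$

Let $\Lambda=32j/\delta^2$. Let $\Pi$ be the spectral projection of $-L$ for $[0,\Lambda]$, and let $N_\Lambda$ be its rank on $L^2(\mu)$. It acts coordinatewise on vector-valued functions. By (20),
$$\|(1-\Pi)\Phi\|^2\le\frac{8jl}\Lambda=\frac{\delta^2l}4 .$$
Also,
$$\|\Pi\Xi\|^2=\operatorname{Tr}(\Pi\Gamma)\le\sqrt{N_\Lambda}\,\|\Gamma\|_{\rm HS}.$$
Combining these bounds with (19) and (21), we find
$$\delta l\le\|\Phi\|\,\|\Pi\Xi\|+\|(1-\Pi)\Phi\|\,\|\Xi\|\le\sqrt{3l}\,\Big(\frac{2\kappa lN_\Lambda}{\sqrt j}\Big)^{1/4}+\frac{\delta l}2 .$$
Hence
$$N_\Lambda\ge\gamma\,l\sqrt j,\qquad\gamma=\frac{\delta^4}{288\kappa}.$$

Choose $j=\lceil(2k/(\gamma l))^2\rceil$, so that $j\le8\gamma^{-2}(k/l)^2$. Then $N_\Lambda\ge2k\ge k+1$, and therefore
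$$\lambda_k\le\Lambda\le\frac{256}{\gamma^2\delta^2}\Big(\frac kl\Big)^2 .$$
Undoing the scaling proves Theorem 2. ∎

## 4. Proof of Corollary 3

We follow Ledoux's heat semigroup argument. Let $P_t=e^{tL}$, with kernel $p_t$. Ledoux [15, §5] proved that
$$\|\mathbf 1_U-P_t\mathbf 1_U\|_{L^1(\mu)}\le2\sqrt t\,\mathrm{Per}_\mu(U)\qquad\text{whenever }2Kt\le1 .$$
Consider the form
$$\mathcal E(f)=\langle f,(1-P_t)f\rangle=\frac12\iint(f(x)-f(y))^2p_t(x,y)\,d\mu(x)\,d\mu(y).$$
It satisfies $\mathcal E(\mathbf 1_U)=\frac12\|\mathbf 1_U-P_t\mathbf 1_U\|_{L^1(\mu)}$.

If $U_0,\dots,U_l$ are disjoint, then for each pair $x,y$ at most two of the differences $\mathbf 1_{U_i}(x)-\mathbf 1_{U_i}(y)$ are nonzero. Therefore
$$\mathcal E\Big(\sum_i a_i\mathbf 1_{U_i}\Big)\le2\sum_i a_i^2\,\mathcal E(\mathbf 1_{U_i})\le2\sqrt t\sum_i a_i^2\,\mathrm{Per}_\mu(U_i).$$
The min–max principle gives $1-e^{-t\lambda_l}\le2\sqrt t\,h_l$. Taking $t=(16h_l^2+2K)^{-1}$ yields $\lambda_l\le16h_l^2+2K$. Now apply Theorem 2. ∎
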